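\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Mab}{Mab}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}

\title[K-stability and the number of divisors]{K-stability cannot be tested on a bounded number of divisors}
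\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A K-unstable Fano variety is destabilised by a single divisorial valuation. We prove that for general polarisations no fixed number of valuations suffices, even on surfaces. For each $k\geq 1$ we construct a smooth polarised surface, with ample canonical class, which is uniformly stable with respect to all normal test configurations whose central fibre has at most $k$ components, and all divisorial measures with at most $k$ atoms, but which is destabilised by a test configuration with $k+1$ components.

In particular, uniform valuative stability in the sense of Dervan--Legendre implies neither K-semistability nor the existence of a constant scalar curvature K\"ahler metric. We prove this last statement in every dimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety and $L$ an ample $\Q$-line bundle on $X$. K-stability of $(X,L)$ is a condition on its test configurations, and when the automorphism group is finite, its uniform version is now known to characterise the existence of a constant scalar curvature K\"ahler (cscK) metric in $c_1(L)$ \cite{BJ-YTD,DZ,AT}. The central fibre of a test configuration can have arbitrarily many components, which is one reason the condition is hard to check.

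For anticanonically polarised Fano varieties, one component is enough. This is a theorem of Li--Xu \cite{LX}, and it underlies the criterion of Fujita and Li \cite{KF,CL}, which tests K-stability on one prime divisor over $X$ at a time. Dervan--Legendre extended the invariant in that criterion to all polarisations, and called the resulting condition \emph{valuative stability} \cite{DL} (see also \cite{YL}). Boucksom--Jonsson extended it further, to probability measures supported on finitely many divisorial valuations, and showed that the resulting \emph{divisorial stability} implies uniform K-stability \cite{BJ}. This leaves the question of how many valuations are really needed. Is one enough, as in the Fano case, or at least some number depending only on the dimension? We show that the answer is no, and that every additional valuation gives a strictly stronger test.

\begin{theorem}\label{main}
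For every $k\geq 1$ there exist a smooth projective surface $X$ with $K_X$ ample, a polarisation $L$ and a constant $\gamma>0$ such that:
\begin{enumerate}[(i)]
\item $\DF(\X,\L)\geq \gamma\|(\X,\L)\|$ for every normal test configuration whose central fibre has at most $k$ irreducible components;
\item $\beta(\mu)\geq\gamma\|\mu\|$ for every divisorial measure $\mu$ with at most $k$ atoms;
\item $\DF(\X,\L)<0$ for some normal test configuration whose central fibre is reduced and has $k+1$ irreducible components.
\end{enumerate}
\end{theorem}

By (iii) and a theorem of Donaldson \cite{SD-Calabi}, there is no cscK metric in $c_1(L)$. There is no restriction on the exponent in (i), and no finite generation hypothesis in (ii). For a single valuation we obtain examples in all dimensions.

\begin{theorem}\label{alldim}
For every $n\geq 2$ there is a smooth polarised variety of dimension $n$, with ample canonical class, which is uniformly valuatively stable but not K-semistable.
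\end{theorem}

The closest earlier result we know of is equivariant. Dervan--Legendre show that on a toric variety the torus-invariant divisors detect only the classical Futaki invariant \cite{DL}. Donaldson's unstable toric surfaces with vanishing Futaki invariant \cite{SD-toric} are therefore not destabilised by any torus-invariant divisor. This says nothing about the other divisors, and such surfaces are never uniformly valuatively stable, because of their automorphisms. Our varieties have finite automorphism group, and all valuations are tested. We know of no earlier result like Theorem \ref{main} for $k\geq 2$.

The way in which our surfaces are destabilised is not new. We use the slope inequality of Ross--Thomas \cite{RT} for a negative definite curve of high genus, as in work of Ross \cite{JR} and Panov--Ross \cite{PR}. Theorem \ref{alldim} follows quickly by combining such an example with the argument behind a sufficient criterion of \cite{DL}. That argument is special to one valuation, and the main work of the paper is the lower bound in Theorem \ref{main} for several.

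We obtain this bound as follows. On a surface, the invariants in Theorem \ref{main} are controlled by integrals of intersection numbers along a path of Zariski decompositions, and we estimate the integrands. Normalise $L$ so that $K_X\cdot L=L^2$. The class $2L-K_X$, whose role goes back to Chen \cite{XC}, is arranged to be slightly negative on $k$ curves $Z_1,\ldots,Z_k$. Imposing vanishing along one of these curves gives a gain, at a cost coming from log discrepancies. The curves meet one another, so the gains reinforce each other, and they exceed the cost only when all $k$ curves are used. Since the curves are transverse, a valuation can be tangent to at most one of them. Thus $k$ nontrivial valuations are needed. Finally, the gain occurs only for small orders of vanishing, so the trivial valuation is needed as well, to end the path early.

The surface in Theorem \ref{main} depends on $k$. We do not know whether the number of components needed can be unbounded as the polarisation varies on a fixed variety.

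\subsection*{Notation}
We work over $\C$. Polarisations are ample $\Q$-line bundles, written additively, and $V=L^n$. We write $A(F)$ for the log discrepancy of a prime divisor $F$ over $X$. A \emph{divisorial valuation} is either $v=c\ord_F$ with $c\in\Q_{>0}$, in which case $A(v)=cA(F)$, or the trivial valuation, in which case $A(v)=0$.

\section{Preliminaries}

\subsection{Test configurations}\label{sec:tc}
Let $(X,L)$ be a smooth polarised variety of dimension $n$. We follow \cite{BHJ}.

\begin{definition}
A \emph{normal test configuration} for $(X,L)$ consists of a normal projective variety $\X$ with a flat $\C^*$-equivariant morphism to $\pr^1$, a relatively ample equivariant $\Q$-line bundle $\L$, and an equivariant identification of $(\X,\L)$ with the product family over $\pr^1\setminus\{0\}$.
\end{definition}

For a $\Q$-divisor $B$ on $X$, let $B_\X$ be the Weil $\Q$-divisor obtained by pulling $B$ back to a resolution of $\X\dashrightarrow X$ and pushing forward to $\X$. The \emph{Donaldson--Futaki invariant} and the \emph{minimum norm} \cite{RD,BHJ} are
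\begin{align*}
\DF(\X,\L)&=\frac1V\left(K_{\X/\pr^1}\cdot\L^n-\frac{n}{n+1}\,\frac{K_X\cdot L^{n-1}}{V}\,\L^{n+1}\right),\\
\|(\X,\L)\|&=\frac1V\left(L_\X\cdot\L^n-\frac{n}{n+1}\,\L^{n+1}\right).
\end{align*}
The pair $(X,L)$ is \emph{K-semistable} if $\DF\geq 0$ for all normal test configurations. Replacing $K_{\X/\pr^1}$ by $K^{\log}=K_{\X/\pr^1}+\X_{0,\mathrm{red}}-\X_0$ defines the \emph{non-Archimedean Mabuchi functional} $\Mab(\X,\L)$. Thus $\DF\geq\Mab$, with equality when $\X_0$ is reduced.

Write $\X_0=\sum_j e_j\E_j$, with the $\E_j$ prime. By \cite[Section 4]{BHJ}, the restriction $v_j$ of $e_j^{-1}\ord_{\E_j}$ to $\C(X)$ is a divisorial valuation, and
\begin{equation}\label{eq:classes}
\L\sim_\Q L_\X+\sum_j e_j\tau_j\E_j,\qquad K^{\log}\sim_\Q (K_X)_\X+\sum_j e_jA(v_j)\E_j
\end{equation}
for some $\tau_j\in\Q$. Adding a multiple of $\X_0$ to $\L$ changes none of the three invariants. We therefore always assume that $\L$ is ample and that all $\tau_j>0$.

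\subsection{Divisorial measures}\label{sec:measures}
Fix divisorial valuations $v_1,\ldots,v_N$. Write the nontrivial ones as $v_j=c_j\ord_{F_j}$, where the $F_j$, which need not be distinct, lie on a smooth projective birational model $\pi\colon Y\to X$. For $\tau\in\R_{>0}^N$ and $t\geq0$, set
\begin{equation}\label{eq:path}
G_t=\max_{v_j\text{ nontrivial}}\ \frac{(t-\tau_j)_+}{c_j}\,F_j,\qquad \tau_*=\min_{v_j\text{ trivial}}\tau_j.
\end{equation}
Here the maximum is taken coefficient by coefficient, an empty maximum is $0$, and an empty minimum is $\infty$. For an ample class $B$, define
$$\Phi(B,\tau)=\int_0^{\tau_*}\vol(\pi^*B-G_t)\,dt,\qquad S_B(\tau)=\frac{\Phi(B,\tau)}{B^n}.$$

A \emph{divisorial measure} with $N$ atoms is a probability measure $\mu=\sum_{j=1}^N \xi_j\delta_{v_j}$, with the $v_j$ distinct and all $\xi_j>0$. We use Boucksom--Jonsson's description of its energy as a Legendre transform, and their result that the energy is differentiable in the polarisation \cite[Section 2]{BJ}.

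\begin{definition}\cite{BJ}
The \emph{energy} and \emph{$\beta$-invariant} of $\mu$ are
$$\|\mu\|_B=\sup_{\tau}\Big(S_B(\tau)-\sum_j\xi_j\tau_j\Big),\qquad \beta(\mu)=\sum_j\xi_jA(v_j)+\frac{d}{d\delta}\Big|_{\delta=0}\|\mu\|_{L+\delta K_X}.$$
We write $\|\mu\|=\|\mu\|_L$.
\end{definition}

The supremum is attained. Indeed, the function being maximised is continuous, it is unchanged on adding the same constant to all $\tau_j$, and $S_B(\tau)-\min_j\tau_j$ is bounded above.

When $\mu$ is the Dirac mass at $\ord_F$, its energy is
$$S_L(F)=\frac1V\int_0^\infty\vol(\pi^*L-tF)\,dt,$$
and $\beta(F):=\beta(\mu)$ is the invariant of \cite{DL} divided by $V$.

\begin{definition}\cite{DL,YL}
We say that $(X,L)$ is \emph{uniformly valuatively stable} if there is a $\gamma>0$ with $\beta(F)\geq\gamma S_L(F)$ for every prime divisor $F$ over $X$.
\end{definition}

The definition in \cite{DL} uses an equivalent norm and tests only dreamy divisors, so it is implied by this one.

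We use two standard properties of the volume on a smooth projective variety of dimension $d$. It is locally Lipschitz on the N\'eron--Severi space, and it is $C^1$ on the big cone \cite{BFJ}. Its derivative in the direction $B$ at a nef and big class $P$ is $d\,P^{d-1}\cdot B$. On a surface, its derivative at any big class is $2P\cdot B$, where $P$ is the positive part in the Zariski decomposition of that class.

\section{Main results}

\subsection{Stability through Zariski decompositions}\label{sec:slices}
Let $X$ be a smooth surface, and suppose that
\begin{equation}\label{eq:normalised}
K_X\cdot L=L^2=V.
\end{equation}
Let $G$ be an effective $\R$-divisor on a smooth model $\pi\colon Y\to X$ such that $\pi^*L-G$ is big, and let $P$ be the positive part of $\pi^*L-G$. Define
\begin{align*}
f(G)&=\sum_{F\subset\Supp G}A(F)\,P\cdot F+P\cdot\pi^*K_X-P^2,\\
g(G)&=P\cdot\pi^*L-P^2.
\end{align*}
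Since $P$ is nef and orthogonal to the negative part, $g(G)=P\cdot G\geq0$. Replacing $G$ by its strict transform on a higher model replaces $P$ by its pullback, so it does not change $f(G)$, $g(G)$ or $P^2$.

The next three lemmas express the invariants through $f$ and $g$. Formulas of this kind appear in \cite{DL} for one divisor, and in \cite{BJ,MW} for several. We include proofs of the versions we need. For a path as in \eqref{eq:path}, put
$$T=\sup\{t\leq\tau_*:\pi^*L-G_t\text{ is big}\},$$
and for $t<T$ let $P_t$ be the positive part of $\pi^*L-G_t$. Write $\mathbf A=(A(v_j))_j$.

\begin{lemma}\label{derivatives}
We have
\begin{align*}
\frac{d}{d\delta}\Big|_{\delta=0^+}S_{L+\delta K_X}(\tau+\delta\mathbf A)&=\frac2V\int_0^Tf(G_t)\,dt,\\
\frac{d}{d\delta}\Big|_{\delta=0}S_{L+\delta L}(\tau)&=\frac2V\int_0^Tg(G_t)\,dt.
\end{align*}
\end{lemma}

\begin{proof}
The coefficients of $G_t$ are convex in $t$ and vanish at $t=0$. Hence if $\pi^*L-G_t$ is pseudoeffective, then $\pi^*L-G_{t'}$ is big for all $t'<t$. So the path meets the boundary of the pseudoeffective cone for at most one $t$. As the volume is locally Lipschitz, we may differentiate $\Phi$ under the integral sign, and only $t<T$ contributes.

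Replacing $\tau$ by $\tau+\delta\mathbf A$, with $\delta>0$, leaves $\tau_*$ unchanged. If $F$ has coefficient $x$ in $G_t$, its new coefficient is $(x-\delta A(F))_+$. The two derivatives of $\Phi$ are therefore
$$2\int_0^TP_t\cdot\Big(\pi^*K_X+\sum_{F\subset\Supp G_t}A(F)F\Big)dt\qquad\text{and}\qquad 2\int_0^TP_t\cdot\pi^*L\,dt.$$
By \eqref{eq:normalised}, both $(L+\delta K_X)^2$ and $(L+\delta L)^2$ have derivative $2V$ at $\delta=0$. Since $\Phi(L,\tau)=\int_0^TP_t^2\,dt$, the quotient rule gives the result.
\end{proof}

\begin{lemma}\label{tc-formula}
Let $(\X,\L)$ be a normal test configuration, and let $G_t$ be the path defined by the $v_j$ and $\tau_j$ of Section \ref{sec:tc}. Then
$$\Mab(\X,\L)=\frac2V\int_0^Tf(G_t)\,dt,\qquad \|(\X,\L)\|=\frac2V\int_0^Tg(G_t)\,dt.$$
\end{lemma}

\begin{proof}
Let $B$ be an ample $\Q$-divisor on $X$, let $\tau'_j\in\Q_{>0}$, and let $z$ be the coordinate on $\pr^1$. For $m$ sufficiently divisible, the sections of $m(B_\X+\sum_j e_j\tau_j'\E_j)$ split into weight spaces indexed by integers $\nu\geq0$. The $\nu$th consists of the sections $z^{-\nu}\phi$, where $\phi\in H^0(X,mB)$ satisfies $v_j(\phi)+m\tau'_j\geq\nu$ for all $j$. These dimensions decrease with $\nu$, so summing them and letting $m\to\infty$ gives
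\begin{equation}\label{eq:totalvolume}
\vol\Big(B_\X+\sum_je_j\tau_j'\E_j\Big)=3\Phi(B,\tau').
\end{equation}
In particular $\L^3=3\Phi(L,\tau)$.

Let $\D$ be a Weil $\Q$-divisor on $\X$, and write $\D=\D_1-\D_2$ with $\D_1$ Cartier and $\D_2$ effective. On a resolution $q$ of $\X$, set $\D'=q^*\D_1-q_*^{-1}\D_2$. For rational $\delta\geq0$, divisible multiples of $\L+\delta\D$ and of $q^*\L+\delta\D'$ have the same sections. As $q^*\L$ is nef and big, the right derivative of $\vol(\L+\delta\D)$ at $0$ is $3\L^2\cdot\D$. Taking $\D=K^{\log}$ and $\D=L_\X$, and using \eqref{eq:classes} and \eqref{eq:totalvolume}, we find
\begin{align*}
\L^2\cdot K^{\log}&=\frac{d}{d\delta}\Big|_{\delta=0^+}\Phi(L+\delta K_X,\tau+\delta\mathbf A),\\
\L^2\cdot L_\X&=\frac{d}{d\delta}\Big|_{\delta=0^+}\Phi(L+\delta L,\tau).
\end{align*}
Subtracting $\frac23\L^3=2\Phi(L,\tau)$ and dividing by $V$ gives the two derivatives in Lemma \ref{derivatives}.
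\end{proof}

\begin{lemma}\label{measure-formula}
Let $\mu$ be a divisorial measure, and let $G_t$ be the path defined by its atoms and by a vector $\tau$ attaining the supremum in $\|\mu\|$. Then
$$\beta(\mu)\geq\frac2V\int_0^Tf(G_t)\,dt,\qquad\|\mu\|=\frac2V\int_0^Tg(G_t)\,dt.$$
\end{lemma}

\begin{proof}
For small $\delta\geq0$ we have
$$\|\mu\|_{L+\delta K_X}+\delta\sum_j\xi_jA(v_j)\geq S_{L+\delta K_X}(\tau+\delta\mathbf A)-\sum_j\xi_j\tau_j,$$
with equality at $\delta=0$. Comparing right derivatives proves the first claim.

A change of variables shows that $S_L(c\tau)=cS_{L/c}(\tau)$ for $c>0$. Hence $cS_{L/c}(\tau)-c\sum_j\xi_j\tau_j$ is maximal at $c=1$. The vanishing of its derivative there says that $\|\mu\|=\frac{d}{d\delta}|_{\delta=0}S_{L+\delta L}(\tau)$, which proves the second claim.
\end{proof}

\subsection{Construction of the surfaces}\label{sec:surfaces}
Fix $k\geq1$. Take $k$ general lines in $\pr^2$ and a general curve $\Gamma$ of degree $k+1$. Let $X'$ be the blowup of $\pr^2$ at the $k(k+1)$ points where $\Gamma$ meets the lines. Let $Z_1,\ldots,Z_k$ be the strict transforms of the lines, let $H$ be that of $\Gamma$, and let $h$ be the pullback of the class of a line. With $Z=\sum_iZ_i$ we have
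$$H\sim h+Z,\qquad K_{X'}\sim(k-2)h-H.$$
The system $|H|$ is base point free, because $|h|$ is and $H$ is disjoint from $Z$. The only curves on which $h$ is trivial are the exceptional curves, and $H$ is positive on these. Thus $xH+yh$ is ample whenever $x,y>0$.

Set $b=10^5k^2$, and let $a$ be a positive integer, to be chosen. Let $X\to X'$ be the double cover branched along a general member of $|2(a+1)H+2(b-k+2)h|$. From now on $H,h,Z_i,Z$ denote the pullbacks to $X$. By Bertini's theorem, $X$ is smooth, the $Z_i$ are smooth and irreducible, and $Z$ has simple normal crossings. The class
$$K_X\sim aH+bh\sim(a+b)H-bZ$$
is ample, and
\begin{equation}\label{eq:intersections}
H^2=2(k+1),\qquad H\cdot Z_i=0,\qquad Z_i^2=-2k,\qquad Z_i\cdot Z_{i'}=2\quad(i\neq i').
\end{equation}
In particular $Z\cdot Z_i=-2$ and $Z^2=-2k$.

We next choose the polarisation. For an integer $r\geq2$ the class $rH-Z$ is ample. Put
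$$\ell=\frac{K_X\cdot(rH-Z)}{(rH-Z)^2}=\frac{(k+1)r(a+b)-kb}{(k+1)r^2-k},\qquad\lambda=r\ell,\qquad L=\lambda H-\ell Z.$$
Then $L$ is a polarisation satisfying \eqref{eq:normalised}, and
$$2L-K_X\sim_\Q\theta H+\eta Z,\qquad\text{where }\theta=2\lambda-a-b\text{ and }\eta=b-2\ell.$$
We require that
\begin{equation}\label{eq:eta}
2.4\sqrt\ell<\eta<2.5\sqrt\ell.
\end{equation}
This confines $\ell$ to a nonempty bounded open interval depending only on $k$, on which
\begin{equation}\label{eq:ell}
\ell\geq10^4k^2.
\end{equation}
As a function of $a$, the number $\ell$ is affine and increasing, and both its slope and its value at $a=0$ tend to $0$ as $r\to\infty$. So for every large $r$ we can, and do, choose $a$ so that \eqref{eq:eta} holds. Since
$$a+b=\lambda+\frac{k(b-\ell)}{(k+1)r},$$
we have $a/\lambda\to1$, $\theta/\lambda\to1$ and $V\to\infty$ as $r\to\infty$. We take $r$ large enough that
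\begin{equation}\label{eq:lambda}
a\geq\tfrac34\lambda,\qquad\theta\geq\tfrac34\lambda,\qquad\lambda>\ell+\eta.
\end{equation}

\begin{proposition}\label{unstable}
There is a normal test configuration for $(X,L)$ with negative Donaldson--Futaki invariant, whose central fibre is reduced and has $k+1$ components.
\end{proposition}

\begin{proof}
Let $\X$ be the blowup of $X\times\pr^1$ along $Z\times\{0\}$, with exceptional divisor $\E$. Its only singularities are ordinary double points over the nodes of $Z$, so it is normal. Its central fibre is reduced, and consists of a copy of $X$ and a ruled surface over each $Z_i$. The associated valuations are the trivial one and the $\ord_{Z_i}$.

Put $x=\frac34(\eta-1)$. By \eqref{eq:lambda}, the class
$$L-tZ\equiv(\lambda-\ell-t)H+(\ell+t)h$$
is ample for $0\leq t\leq x$. Hence $L_\X-x\E$ is relatively ample \cite{RT}, and we let $\L$ be its sum with a large multiple of $\X_0$. After translating the parameter, and discarding an initial interval on which $G_t=0$ and $f(G_t)=0$, the associated path is $tZ$ for $0\leq t\leq x$. Its positive part is $L-tZ$, so for $t>0$
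$$f(tZ)=(L-tZ)\cdot(Z+K_X)-(L-tZ)^2=2k\big(\ell-(\eta-1)t+t^2\big).$$
By Lemma \ref{tc-formula},
$$\DF(\X,\L)=\frac{4kx}{V}\Big(\ell-\frac{(\eta-1)x}{2}+\frac{x^2}{3}\Big)=\frac{4kx}{V}\Big(\ell-\frac{3}{16}(\eta-1)^2\Big).$$
This is negative, since $\eta-1>2.39\sqrt\ell$ and $2.39^2>16/3$.
\end{proof}

\subsection{The main estimate}
We keep the surface of Section \ref{sec:surfaces}, and set $\epsilon=1/(10\sqrt\ell)$.

\begin{proposition}\label{estimate}
If $r$ is sufficiently large, the following hold for all $Y$, $G$ and $P$ as in Section \ref{sec:slices}.
\begin{enumerate}[(i)]
\item If $G$ has at most $k-1$ components, then $f(G)\geq\epsilon g(G)$.
\item In general, $f(G)\geq\epsilon g(G)-\frac{\epsilon}{4}P^2$.
\end{enumerate}
\end{proposition}

We first fix notation. Each exceptional component $F$ of $G$ is obtained by repeatedly blowing up its centre, which produces a sequence of infinitely near points $p_1(F),p_2(F),\ldots$ with $p_1(F)\in X$. As the invariants do not depend on the model, we may assume that $Y$ is obtained by blowing up exactly the points occurring in these sequences. Let $E_p$ be the total transform on $Y$ of the exceptional curve of such a point $p$.

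Let $G^-$ be the negative part of $\pi^*L-G$. Put $D=\pi_*(G+G^-)$ and $M=\pi_*P$. Then $D$ is effective and $M\equiv L-D$ is nef. With $m_p=P\cdot E_p\geq0$ we have
\begin{equation}\label{eq:decomposition}
P\equiv\pi^*M-\sum_pm_pE_p,\qquad G+G^-=\pi^*D+\sum_pm_pE_p.
\end{equation}
The second identity is an equality of divisors, because the difference of its two sides is exceptional and numerically trivial.

By the Hodge index theorem, $|\alpha|=\sqrt{-\alpha^2}$ is a Euclidean norm on $H^\perp$. Write $D\equiv sH+\Delta$ with $\Delta\in H^\perp$. As $H$ is nef, $0\leq s\leq\lambda$. Set
$$\sigma=-D\cdot Z,\qquad w=|\Delta|^2+\sum_pm_p^2.$$
Using $P^2=(L-D)^2-\sum_pm_p^2$ and \eqref{eq:normalised}, we compute
\begin{align}
P\cdot\pi^*K_X-P^2&=H^2s(\theta-s)-\eta\sigma+w,\label{eq:f}\\
g(G)&=H^2s(\lambda-s)+\ell\sigma+w,\label{eq:g}\\
V-P^2&=H^2s(2\lambda-s)+2\ell\sigma+w.\label{eq:V}
\end{align}
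Finally, let $I=\{i:Z_i\subset\Supp D\}$, let $j=|I|$, and let $Z_I=\sum_{i\in I}Z_i$.

\begin{lemma}\label{three}
With this notation:
\begin{enumerate}[(i)]
\item $\sum_{F\subset\Supp G}A(F)\,P\cdot F\geq 2j\ell-\sqrt{2kjw}$;
\item $\sigma\leq\sqrt{2jw/(k+1-j)}$;
\item if $j=k$ and $G$ has at most $k-1$ components, then $w\geq 4\ell^2/(3k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:intersections} we have $Z_I\cdot Z_i=-2(k+1-j)$ for $i\in I$. Hence
$$|Z_I|^2=2j(k+1-j)\leq 2kj.$$

(i) By \eqref{eq:decomposition}, each component $F$ of $\pi^*Z_I$ is a component of $G$ or of $G^-$. In the latter case $P\cdot F=0$. Since $Z_I$ has simple normal crossings, $A(F)\geq\ord_F(Z_I)$ for every $F$. As $P$ is nef, it follows that
$$\sum_{F\subset\Supp G}A(F)\,P\cdot F\geq P\cdot\pi^*Z_I=M\cdot Z_I=2j\ell-\Delta\cdot Z_I.$$
Now apply the Cauchy--Schwarz inequality on $H^\perp$.

(ii) The divisor $Z-(k+1-j)^{-1}Z_I$ is effective, is supported on $Z$, and has intersection number zero with $Z_i$ for each $i\in I$. It therefore meets every component of $D$ nonnegatively. Thus
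$$\sigma\leq\frac{-D\cdot Z_I}{k+1-j}\leq\frac{|\Delta|\,|Z_I|}{k+1-j}\leq\sqrt{\frac{2jw}{k+1-j}}.$$

(iii) Say that a component $F$ of $G$ \emph{follows} $Z_i$ if either $F$ is the strict transform of $Z_i$, or $F$ is exceptional and $p_2(F)$ exists and lies on the strict transform of $Z_i$. Since the $Z_i$ meet transversally, each $F$ follows at most one of them. So some $Z_i$ is followed by no component of $G$.

The strict transform $\widetilde Z_i\subset Y$ of this curve is not a component of $G$. As $i\in I$, it is a component of $G^-$, and so $P\cdot\widetilde Z_i=0$. If a point $p_d(F)$ with $d\geq2$ lay on a strict transform of $Z_i$, then so would $p_2(F)$. Hence the only blown-up points on $Z_i$ or its strict transforms are of the form $p_1(F)$, and there are fewer than $k$ of these. As $Z_i$ is smooth,
$$M\cdot Z_i=\sum_{p\in Z_i}m_p\leq\sqrt{k}\,\Big(\sum_pm_p^2\Big)^{1/2}.$$
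Therefore
$$2\ell=L\cdot Z_i=M\cdot Z_i+\Delta\cdot Z_i\leq\sqrt{k}\,\Big(\sum_pm_p^2\Big)^{1/2}+\sqrt{2k}\,|\Delta|\leq\sqrt{3kw},$$
which gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}]
Write $f=f(G)$ and $g=g(G)$. The sum involving log discrepancies in the definition of $f$ is nonnegative, and we discard it in the first and third of the following cases.

\emph{Case 1: $s\geq\lambda/2$.} By the Hodge index theorem,
$$P^2\leq M^2\leq\frac{(M\cdot H)^2}{H^2}=(\lambda-s)\,M\cdot H\leq\frac\lambda2\,M\cdot H.$$
Since $M$ is nef, we also have $M\cdot K_X\geq a\,M\cdot H$ and $g\leq M\cdot L\leq\lambda\,M\cdot H$. By \eqref{eq:lambda},
$$f\geq M\cdot K_X-P^2\geq\frac\lambda4\,M\cdot H\geq\frac g4\geq\epsilon g.$$

In the remaining cases $s<\lambda/2$, so that $\theta-s\geq\lambda/4$. Put $u=H^2s\lambda\geq0$. Then \eqref{eq:f} and \eqref{eq:g} give
\begin{equation}\label{eq:near}
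P\cdot\pi^*K_X-P^2\geq\frac u4+w-\eta\sigma,\qquad g\leq u+w+\ell\sigma.
\end{equation}

\emph{Case 2: $s<\lambda/2$ and $j\leq k-1$.} Here $\sigma\leq\sqrt{jw}$ by Lemma \ref{three}(ii). Together with Lemma \ref{three}(i), this yields
$$f\geq\frac u4+w+2j\ell-\big(\eta+\sqrt{2k}\big)\sqrt{jw}.$$
By \eqref{eq:eta} and \eqref{eq:ell}, $\eta+\sqrt{2k}\leq2.52\sqrt\ell$. Moreover $\sqrt{j\ell w}\leq(w+2j\ell)/\sqrt8$, and $2.52/\sqrt8<0.9$. Hence
$$f\geq\frac u4+\frac{w+2j\ell}{10},\qquad g\leq u+w+\ell\sqrt{jw}\leq u+\sqrt\ell\,(w+2j\ell).$$
Again $f\geq\epsilon g$.

\emph{Case 3: $s<\lambda/2$ and $j=k$.} Now $\sigma\leq\sqrt{2kw}$. Since $\eta+\epsilon\ell\leq2.6\sqrt\ell$ and $\epsilon\leq10^{-3}$, the inequalities \eqref{eq:near} give
\begin{equation}\label{eq:last}
f-\epsilon g\geq\frac u5+\frac{9w}{10}-4\sqrt{k\ell w}\geq\frac u5+\frac w2-10k\ell.
\end{equation}
If $G$ has at most $k-1$ components, then $w\geq20k\ell$ by Lemma \ref{three}(iii) and \eqref{eq:ell}, so $f\geq\epsilon g$. This completes the proof of (i).

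For (ii) we may suppose that $f<\epsilon g$, which happens only in Case 3. By \eqref{eq:last}, $u\leq50k\ell$ and $w\leq20k\ell$. Then \eqref{eq:V} gives
$$V-P^2\leq2u+2\ell\sqrt{2kw}+w\leq C,$$
where $C$ depends only on $k$, because $\ell\leq b/2$. As $V\to\infty$ with $r$, we may choose $r$, independently of $G$, so that $\frac\epsilon4(V-C)\geq10k\ell$. Then \eqref{eq:last} gives $f-\epsilon g\geq-10k\ell\geq-\frac\epsilon4P^2$.
\end{proof}

\subsection{Applications to K-stability}
Fix $r$ as in Proposition \ref{estimate}. We now integrate the estimate along a path.

\begin{corollary}\label{integrated}
For any path $G_t$ defined by at most $k$ divisorial valuations,
$$\int_0^Tf(G_t)\,dt\geq\frac\epsilon2\int_0^Tg(G_t)\,dt.$$
\end{corollary}

\begin{proof}
If at most $k-1$ of the valuations are nontrivial, then Proposition \ref{estimate}(i) applies for every $t<T$. So suppose that there are $k$ valuations, all nontrivial. Then $\tau_*=\infty$, and so $P_t^2\to0$ as $t\to T$.

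Let $t_0=\max_j\tau_j$. For $t\leq t_0$ the divisor $G_t$ has at most $k-1$ components, so we may assume that $t_0<T$. The two parts of Proposition \ref{estimate} then give
\begin{equation}\label{eq:error}
\int_0^Tf(G_t)\,dt\geq\epsilon\int_0^Tg(G_t)\,dt-\frac\epsilon4\int_{t_0}^TP_t^2\,dt.
\end{equation}
For $t>t_0$, each nonzero coefficient of $G_t$ is piecewise of the form $(t-\tau_j)/c_j$. Thus the derivative $\dot G_t$ satisfies $(t-t_0)\dot G_t\leq G_t$ for all but finitely many such $t$. Since $\frac{d}{dt}P_t^2=-2P_t\cdot\dot G_t$, integration by parts gives
$$\int_{t_0}^TP_t^2\,dt=2\int_{t_0}^T(t-t_0)\,P_t\cdot\dot G_t\,dt\leq2\int_{t_0}^TP_t\cdot G_t\,dt\leq2\int_0^Tg(G_t)\,dt.$$
Substituting this into \eqref{eq:error} proves the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\gamma=\epsilon/2$. Part (i) follows from Corollary \ref{integrated}, Lemma \ref{tc-formula} and the inequality $\DF\geq\Mab$. Part (ii) follows from Corollary \ref{integrated} and Lemma \ref{measure-formula}. Part (iii) is Proposition \ref{unstable}.
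\end{proof}

In higher dimensions we use a special case of the sufficient criterion of Dervan--Legendre \cite{DL}, whose short proof we include.

\begin{proof}[Proof of Theorem \ref{alldim}]
Put $\rho=(2n+1)/(2n+2)$. Take $(X,L)$ as in Section \ref{sec:surfaces} with $k=1$, and with $r$ so large that $a>\rho\lambda$. Then
$$K_X-\rho L\equiv(a-\rho\lambda+\rho\ell)H+(b-\rho\ell)h$$
is ample. Let $W$ be a smooth projective variety of dimension $n-2$ with $K_W$ ample, which is a point if $n=2$. Set $\widehat X=X\times W$ and $\widehat L=L+K_W$. Then $K_{\widehat X}$ and $K_{\widehat X}-\rho\widehat L$ are ample, and $K_{\widehat X}\cdot\widehat L^{n-1}=\widehat L^n$ by \eqref{eq:normalised}.

Let $(\X,\L)$ be the test configuration of Proposition \ref{unstable}. Expanding the intersection numbers gives $\DF(\X\times W,\L+K_W)=\DF(\X,\L)<0$. So $(\widehat X,\widehat L)$ is not K-semistable.

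Now let $F$ be a prime divisor over $\widehat X$. The function $B\mapsto\int_0^\infty\vol(\pi^*B-tF)\,dt$ is homogeneous of degree $n+1$, and does not decrease when an ample class is added to $B$. Hence for small $\delta\geq0$,
$$S_{\widehat L+\delta K_{\widehat X}}(F)\geq\frac{(1+\rho\delta)^{n+1}}{1+n\delta+O(\delta^2)}\,S_{\widehat L}(F).$$
Taking right derivatives at $\delta=0$ gives
$$\beta(F)\geq A(F)+\big((n+1)\rho-n\big)S_{\widehat L}(F)\geq\tfrac12S_{\widehat L}(F).$$
Thus $(\widehat X,\widehat L)$ is uniformly valuatively stable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFJ}
S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}. J. Algebraic Geom. 18 (2009), 279--308.

\bibitem{BHJ}
S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}. Ann. Inst. Fourier (Grenoble) 67 (2017), 743--841.

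\bibitem{BJ}
S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}. J. Reine Angew. Math. 805 (2023), 1--53.

\bibitem{BJ-YTD}
S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}. arXiv:2509.15016.

\bibitem{XC}
X. Chen, \emph{On the lower bound of the Mabuchi energy and its application}. Int. Math. Res. Not. 2000, no. 12, 607--623.

\bibitem{DZ}
T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}. arXiv:2509.15173.

\bibitem{RD}
R. Dervan, \emph{Uniform stability of twisted constant scalar curvature K\"ahler metrics}. Int. Math. Res. Not. 2016, no. 15, 4728--4783.

\bibitem{DL}
R. Dervan and E. Legendre, \emph{Valuative stability of polarised varieties}. Math. Ann. 385 (2023), 357--391.

\bibitem{SD-toric}
S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}. J. Differential Geom. 62 (2002), 289--349.

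\bibitem{SD-Calabi}
S. K. Donaldson, \emph{Lower bounds on the Calabi functional}. J. Differential Geom. 70 (2005), 453--472.

\bibitem{KF}
K. Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}. J. Reine Angew. Math. 751 (2019), 309--338.

\bibitem{CL}
C. Li, \emph{K-semistability is equivariant volume minimization}. Duke Math. J. 166 (2017), 3147--3218.

\bibitem{LX}
C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}. Ann. of Math. (2) 180 (2014), 197--232.

\bibitem{YL}
Yaxiong Liu, \emph{Openness of uniformly valuative stability on the K\"ahler cone of projective manifolds}. Math. Z. 303 (2023).

\bibitem{MW}
P. Mesquita-Piccione and D. Witt Nystr\"om, \emph{A transcendental non-Archimedean Calabi--Yau theorem with applications to the cscK problem}. Preprint (2025).

\bibitem{PR}
D. Panov and J. Ross, \emph{Slope stability and exceptional divisors of high genus}. Math. Ann. 343 (2009), 79--101.

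\bibitem{JR}
J. Ross, \emph{Unstable products of smooth curves}. Invent. Math. 165 (2006), 153--162.

\bibitem{RT}
J. Ross and R. Thomas, \emph{An obstruction to the existence of constant scalar curvature K\"ahler metrics}. J. Differential Geom. 72 (2006), 429--466.

\bibitem{AT}
A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson Conjecture through Special Fujita Approximations}. arXiv:2605.30063.

\end{thebibliography}
\end{document}
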